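# A Wiener–Hopf factorization in the quadrant, and two-dimensional ruin with dependent claims

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\psi$ be the Laplace exponent of a planar Lévy process with no positive jumps, arbitrary jump dependence and nonnegative Gaussian covariance. We prove that $\psi$ factors, uniquely up to a constant, as the exponent of a process with *independent* coordinates times a Bernstein function. The factors are given by a Spitzer-type series of positive terms, which converges at a universal geometric rate. This solves the two-company ruin problem for arbitrarily dependent claims, with or without mutual deficit coverage. It also solves the two-node Lévy fluid network with dependent inputs. We prove the duality between these two models that Ivanovs and Boxma suspected, and we compute the persistence exponent of spectrally negative stable processes in the quadrant.

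## 1. Introduction

### The problem

Inequalities between vectors are coordinatewise. Let $X=(X_1,X_2)$ be a Lévy process with jumps in $(-\infty,0]^2$, mean $\mu=\mathbb E X(1)$, and exponent

$$
\psi(s)=\log \mathbb E e^{s\cdot X(1)}=b\cdot s+\tfrac12 s\cdot\Sigma s+\int_{\mathbb R_+^2}\big(e^{-s\cdot x}-1+s\cdot x\,1_{|x|\le1}\big)\,\nu(dx).
$$

The exponent is continuous on $\mathbb D=\{\Re s_1\ge0,\ \Re s_2\ge0\}$ and holomorphic in its interior. Unless stated otherwise we assume:

* **(A1)** Neither coordinate has nonincreasing paths.
* **(A2)** $\Sigma_{12}\ge0$.

Nothing is assumed about $\nu$. In particular, every bivariate Cramér–Lundberg process is included.

Company $i$ has capital $x_i+X_i(t)$ before transfers. A unit received by company $i$ costs the other company $r_i\in(0,\infty]$, where $r_1r_2>1$. Put

$$
a_i=1/r_i,\qquad R=\begin{pmatrix}1&-a_1\\-a_2&1\end{pmatrix}.
$$

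If $V_i(t)$ is the total paid out by company $i$, the capital vector is $x+X(t)-RV(t)$. The pair *survives on $[0,T]$* if some nondecreasing càdlàg $V\ge0$ keeps this vector nonnegative on $[0,T]$. Let $\phi_T(x)$ be the probability of this event, and set

$$
\phi=\lim_{T\to\infty}\phi_T,\qquad F(s)=\int_{\mathbb R_+^2}e^{-s\cdot x}\phi(x)\,dx .
$$

The *net profit condition* is $\mu_1+a_1\mu_2>0$ and $\mu_2+a_2\mu_1>0$.

For $r_1=r_2=\infty$ this is the classical two-dimensional ruin problem [1, XIII.9]. For finite $r_i$ it is the model of Ivanovs and Boxma [14], extended to Lévy processes. To see this, use the receipts $U_1=a_1V_2$ and $U_2=a_2V_1$. The constraints read $U_1\ge r_2U_2-x_1-X_1$ and symmetrically, so they are preserved under infima. The least feasible $U$ is non-anticipating and satisfies

$$U_1(t)=\sup_{u\le t}\big(r_2U_2(u)-x_1-X_1(u)\big)^+$$

and the symmetric equation. For compound Poisson claims, induction on the claims shows that this is the recursion in [14], and that feasibility fails exactly at the ruin time defined there.

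The associated queueing model is the reflected process

$$
Z=-X+RL\ge0,\qquad Z(0)=0,
$$

where $L_i$ is nondecreasing and increases only when $Z_i=0$. It covers coupled processors, two-node fluid networks and, for $R=I$, parallel queues with simultaneous arrivals [7].

### What was known

* **Independent coordinates.** Ivanovs and Boxma [14] found $F$ for independent compound Poisson claims. Boxma and Ivanovs [7], building on [9], found the stationary law of $Z$ for independent Lévy inputs. The paper [14] leaves dependent claims unsolved and poses the Lévy extension as an open problem. It also observes that the two solutions hint at an unidentified duality.
* **Ordered dependence.** Without transfers, explicit solutions are known for proportional claims [2] and for ordered claims [3, 15]. The paper [3] includes a stochastic decomposition.
* **General compound Poisson input.** Cohen [8] treated the queue through a Riemann boundary value problem, using conformal maps that are defined only implicitly. Its application to ruin without transfers is outlined in [3], where the solution is described as very complicated. For mutual coverage with common shocks, recent work [4] constructs the model and estimates ruin probabilities by simulation.
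* **Brownian motion.** Without jumps, both problems have explicit solutions [11, 12].

### What is new

We show that dependence can be removed exactly, by one factorization that serves all transfer costs at once (Theorems 1 and 4). We compute its factors from the marginal laws of $X$ (Theorem 2). Together with the duality (Theorem 3), this gives $F$ for every $X$ satisfying (A1), (A2) and the net profit condition (Theorem 5).

For the classical problem, the result is a two-dimensional Pollaczek–Khinchine formula:

$$
\boxed{\,F(s)=\frac{\mu_1\mu_2}{\psi(s)}\left(\frac1{\kappa_1(s_1)}+\frac1{\kappa_2(s_2)}\right),\qquad
\kappa_i(s)=\mu_i s\,\exp\int_0^\infty(1-e^{-sy})\,m_i(dy).\,}\tag{1}
$$

The measures $m_i$ are given by the series (4) below.

Three earlier ideas enter the construction. Identity (11) is a hitting-point identity of the kind used by Cohen [8]. The time reversal that follows it is the duality of stopping times of Greenwood and Shaked [13]. For driftless correlated Brownian motion, Duplantier, Miller and Sheffield [10] showed that cutting out cone excursions leaves two independent stable processes. The Liouville argument in Section 7 follows [7, 9].

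## 2. Results

An *SN exponent* is the Laplace exponent $\kappa$ of a real Lévy process with no positive jumps, such that $\kappa(\infty)=\infty$. A *Bernstein function*, of one or two variables, has the form

$$
H(s)=h+d\cdot s+\int(1-e^{-s\cdot y})\,\eta(dy),
$$

where $h\ge0$, $d\ge0$, and $\eta$ is a measure on the nonnegative orthant with $\int(1\wedge|y|)\,\eta(dy)<\infty$. We write $e_q$ for an independent exponential time of rate $q$.

**Theorem 1 (factorization).** *For every $q\ge0$ there are SN exponents $\kappa_1,\kappa_2$, a constant $k\ge0$ and a Bernstein function $H$ such that*

$$
\psi(s_1,s_2)-q=\big(\kappa_1(s_1)+\kappa_2(s_2)-k\big)\,H(s_1,s_2),\qquad s\in\mathbb D. \tag{2}
$$

*They are unique up to replacing $(\kappa_1,\kappa_2,k,H)$ by $(c\kappa_1,c\kappa_2,ck,H/c)$ with $c>0$. If $\Sigma_{12}<0$, no such factorization exists.*

*If $q>0$ or $\max_i\mu_i>0$, then $H(0)>0$, and we normalize $H(0)=1$. Then $k=q$, and for $q=0$ we have $\kappa_i'(0+)=\mu_i$.*

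We write $X^*$ for the Lévy process whose coordinates are independent with exponents $\kappa_1,\kappa_2$. It depends on $q$. We write $\Phi_i$ for the right inverse of $\kappa_i$.

To compute the factors, suppose that $q=0$ and $\mu\ge0$. Section 5 reduces every other case to this one by an Esscher transform. Let $T_i(x)=\inf\{t:X_i(t)>x\}$, and define sub-Markov kernels on $(0,\infty)$ by

$$
P_1(x,dy)=\mathbb P\big(-X_1(T_2(x))\in dy\big),\qquad P_2(x,dy)=\mathbb P\big(-X_2(T_1(x))\in dy\big).
$$

Kendall's identity expresses them through the marginal laws of $X$:

$$
P_1(x,dy)\,dx=x\int_0^\infty \mathbb P\big(X_2(t)\in dx,\,-X_1(t)\in dy\big)\,\frac{dt}t, \tag{3}
$$

and symmetrically for $P_2$. With $\ell(dx)=dx/x$, set

$$
\begin{aligned}
m_1&=\ell P_1+\ell P_2P_1+\ell P_1P_2P_1+\cdots,\\
m_2&=\ell P_2+\ell P_1P_2+\ell P_2P_1P_2+\cdots.
\end{aligned}\tag{4}
$$

**Theorem 2 (Spitzer formula in the quadrant).** *Let $q=0$ and $\mu\ge0$. Then $k=0$, and for $s>s'>0$,*

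$$
\log\frac{\kappa_i(s)/s}{\kappa_i(s')/s'}=\int_0^\infty\big(e^{-s'y}-e^{-sy}\big)\,m_i(dy). \tag{5}
$$

*The remainder after $n$ terms of (4) is at most $(15/16)^n m_i$. The resulting error in (5) is at most $(15/16)^n\log(s/s')$, for every $X$.*

**Theorem 3 (duality).** *For an arbitrary Lévy process $X$ in $\mathbb R^2$,*

$$
\phi_T(x)=\mathbb P\big(R^{-1}Z(T)\le R^{-1}x\big). \tag{6}
$$

*If the means are finite and satisfy the net profit condition, then $Z(T)$ converges in law to a finite $Z(\infty)$, and (6) holds for $T=\infty$.*

Thus the risk model with costs $r_i$ is dual to the coupled processors with coupling constants $1/r_i$.

The next two theorems use some one-dimensional Wiener–Hopf factors. Assume the net profit condition, take $q=0$, and label the companies so that $\mu_1>0$. Put $\beta_i(w)=w/\Phi_i(w)$ and, for $w\in i\mathbb R$,

$$
A(w)=\beta_1(w)+a_1\beta_2(-w),\qquad B(w)=a_2\beta_1(w)+\beta_2(-w).
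$$

The $\beta_i$ are Bernstein functions. Hence $A(w)=A(0)-\log\mathbb Ee^{-wJ(1)}$ for a difference $J$ of independent subordinators, and $A(0)=\mu_1^++a_1\mu_2^+>0$. The classical factorization is

$$
A(w)=A(0)A_+(w)A_-(-w),\qquad
A_\pm(w)=\exp\int_0^\infty e^{-A(0)t}\,\mathbb E\big[1-e^{-w(\pm J(t))^+}\big]\frac{dt}t .
$$

Define $B_\pm$ in the same way. Let $\gamma=(\mu_2+a_2\mu_1)/(1-a_1a_2)$ and, for $s_i>\Phi_i(0)$,

$$
f_1(s_1)=\gamma\,\frac{B_+(\kappa_1(s_1))}{A_+(\kappa_1(s_1))},\qquad
f_2(s_2)=\gamma\,\frac{A(0)}{B(0)}\,\frac{A_-(\kappa_2(s_2))}{B_-(\kappa_2(s_2))}. \tag{7}
$$

**Theorem 4 (the queue).** *Let $Z^*$ be the reflected process driven by $X^*$, with the same matrix $R$. Let $\xi\ge0$ be an independent random vector with $\mathbb Ee^{-s\cdot\xi}=1/H(s)$. Neither $X^*$ nor $\xi$ depends on $R$.*

*(i) For $q>0$, $\;Z(e_q)\overset d=Z^*(e_q)+\xi$.*

*(ii) For $q=0$, under the net profit condition, $Z(\infty)\overset d=Z^*(\infty)+\xi$. For $s_i>\Phi_i(0)$, the transform $f(s)=\mathbb Ee^{-s\cdot Z(\infty)}$ is given by*

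$$
\psi(s)f(s)=(s_2-a_1s_1)f_1(s_1)+(s_1-a_2s_2)f_2(s_2). \tag{8}
$$

The vector $\xi$ is the subordinator with exponent $H-1$, evaluated at time $e_1$. Taking $R=I$ shows that the joint stationary workload of two parallel queues is infinitely divisible, whatever the dependence between the jumps.

**Theorem 5 (ruin).** *Under the net profit condition, for $s_i>\Phi_i(0)$,*

$$
\begin{aligned}
F(s)={}&\frac{(r_2-a_1)f_1(s_1)}{s_2-r_2s_1}\left(\frac1{\psi(s_1,r_2s_1)}-\frac1{\psi(s)}\right)\\
&+\frac{(r_1-a_2)f_2(s_2)}{s_1-r_1s_2}\left(\frac1{\psi(r_1s_2,s_2)}-\frac1{\psi(s)}\right).
\end{aligned}\tag{9}
$$

*The apparent singularities are removable. If $r_2=\infty$, the first term is read as $f_1(s_1)/(s_1\psi(s))$, and symmetrically if $r_1=\infty$. For $r_1=r_2=\infty$ the formula is (1).*

For independent compound Poisson claims, $H=1$ and (9) is the main theorem of [14].

**Theorem 6 (persistence).** *Let $X$ be strictly $\alpha$-stable, $1<\alpha<2$, with no positive jumps and with nonzero coordinates. Put $\varrho=\mathbb P(X_1(1)>0,\ X_2(1)>0)$. Then for $x\in(0,\infty)^2$, as $T\to\infty$,*

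$$
\mathbb P\big(x+X(t)\ge0\ \text{ for all }t\le T\big)=T^{-\chi+o(1)},\qquad \chi=1-\frac2\alpha+\frac1{\alpha^2\varrho}.
$$

Identical coordinates give $\chi=1-1/\alpha$, and independent ones give twice this, as they must. Formally setting $\alpha=2$ gives the Brownian exponent $\pi/(2\omega)$ for a wedge of angle $\omega=2\pi\varrho$. We know of no earlier explicit value for other spectral measures.

## 3. Standard facts

We use the following results. See [6] for (F1), [5, 17] for (F2) and (F3), and [19, Ch. 14] for (F4).

**(F1)** Bernstein functions are concave and nondecreasing, and satisfy $\Re H(s)\ge H(\Re s)$. A nonzero one is positive on the open orthant. A finite pointwise limit of Bernstein functions on the open orthant extends continuously to a Bernstein function. In one variable, $H(w)/w\to d$ as $|w|\to\infty$ with $\Re w\ge0$.

**(F2)** Let $Y$ have SN exponent $\kappa$, with right inverse $\Phi$ and upward passage times $T(x)$.

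* $\Phi$ is Bernstein. For $\Re w\ge0$ we have $\mathbb E[e^{-wT(x)};T(x)<\infty]=e^{-x\Phi(w)}$ and $\kappa(\Phi(w))=w$.
* $\beta(w)=w/\Phi(w)$ is Bernstein with zero drift, and $\beta(0)=\kappa'(0+)^+$.
* If $\kappa'(0+)\ge0$, then $\Phi(0)=0$ and $\kappa(s)/s$ is Bernstein.
* Kendall's identity holds: $t\,\mathbb P(T(x)\in dt)\,dx=x\,\mathbb P(Y(t)\in dx)\,dt$.
* With $M(t)=-\inf_{u\le t}Y(u)$,

$$
\mathbb Ee^{-sM(e_w)}=\beta(w)\frac{s-\Phi(w)}{\kappa(s)-w}=\exp\int_0^\infty e^{-wt}\,\mathbb E\big[e^{sY(t)}-1;\,Y(t)<0\big]\frac{dt}t . \tag{10}
$$

**(F3)** The Wiener–Hopf factors $A_\pm,B_\pm$ are Bernstein functions with value $1$ at $0$.

**(F4)** The reflection problem $Z=-X+RL$ has a unique solution, which depends continuously on $X$ in the $J_1$ topology. The regulator $L$ is the least nonnegative nondecreasing càdlàg function with $RL\ge X$. It is continuous if $X$ has no positive jumps.

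Note also that $R^{-1}$ has nonnegative entries.

## 4. Existence of the factorization

### Compound Poisson processes

Let $q>0$ and $\psi(s)=c\cdot s+\hat\nu(s)-\lambda$. Here $c_1,c_2>0$, the measure $\nu$ has mass $\lambda\in(0,\infty)$, and a hat denotes the Laplace transform.

Under $\mathbb P_x$, let $Y=x-X$ and $\zeta=\inf\{t\ge0:Y(t)\notin(0,\infty)^2\}$. Define

$$
\pi(dy)=\int\nu(dx)\,\mathbb E_x\big[e^{-q\zeta};\,Y(\zeta)\in dy\big],\qquad
G(s)=\int\nu(dx)\,\mathbb E_x\!\int_0^\zeta e^{-qt-s\cdot Y(t)}\,dt .
$$

Dynkin's formula gives $\hat\pi-\hat\nu=(\psi-q)G$. Therefore

$$
(\psi(s)-q)(1+G(s))=c\cdot s+\hat\pi(s)-\lambda-q. \tag{11}
$$

Since $Y$ has no negative jumps, $\pi$ is carried by the two nonnegative half-axes. So the right side of (11) equals $\kappa_1(s_1)+\kappa_2(s_2)-k$, where

$$
\kappa_i(s)=c_is-\int(1-e^{-sy_i})\,\pi(dy),\qquad k=q+\lambda-\hat\pi(0)\ge q .
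$$

It remains to show that $H=1/(1+G)$ is Bernstein. Let $S$ be a random walk whose steps have the law of $C-c\,e_{\lambda+q}$, where $C\sim\nu/\lambda$. Put $z=\lambda/(\lambda+q)$, and write $y\gg y'$ for strict inequality in both coordinates. Since $Y$ decreases between jumps, splitting by the number of jumps gives

$$
\begin{aligned}
1+G(s)&=\sum_{n\ge0}z^n\,\mathbb E\big[e^{-s\cdot S_n};\ S_j\gg0\text{ for }1\le j\le n\big]\\
&=\sum_{n\ge0}z^n\,\mathbb E\big[e^{-s\cdot S_n};\ S_n\gg S_j\text{ for }0\le j<n\big].
\end{aligned}
$$

The second line follows by reversing the order of the steps.

Call $n$ a record time if $S_n\gg S_j$ for all $j<n$. After a record time, the later record times are exactly those of the shifted walk, because $\gg$ is transitive. Let $\tau$ be the first positive record time. By the strong Markov property, the last sum is geometric with ratio $\mathbb E[z^\tau e^{-s\cdot S_\tau};\tau<\infty]$. Thus

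$$
H(s)=1-\mathbb E\big[z^\tau e^{-s\cdot S_\tau};\ \tau<\infty\big].
$$

This is Bernstein, because $S_\tau\gg0$.

### Passing to the limit

**Lemma 7.** *Suppose that $\psi_n-q_n=K_nH_n$ are factorizations of the form (2), normalized by $H_n(1,1)=1$. Suppose that $\psi_n-q_n\to\psi-q$ on $(0,\infty)^2$, where $\psi$ satisfies (A1). Then along a subsequence $K_n\to K$ and $H_n\to H$ on $(0,\infty)^2$, and $\psi-q=KH$ is a factorization of the form (2).*

*Proof.* Concavity and monotonicity give

$$\min(1,s_1,s_2)\le H_n(s)\le\max(1,s_1,s_2).$$

So a subsequence of these concave functions converges to a positive limit $H$, which is Bernstein by (F1). Along it, $K_n\to K=(\psi-q)/H$.

The limit has the form $K(s)=u_1(s_1)+u_2(s_2)$, with $u_i$ smooth and convex. Second differences of an SN exponent are completely monotone, and this property passes to pointwise limits. Hence each $u_i''$ is completely monotone.

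By convexity,

$$
K_n(\varepsilon s)\le\varepsilon K_n(s)-(1-\varepsilon)k_n,\qquad 0<\varepsilon<1. \tag{12}
$$

Therefore $u_1(0+)+u_2(0+)\le0$. A convex function is bounded below near $0$, so both limits are finite. Integrating $u_i''$ twice shows that $\kappa_i=u_i-u_i(0+)$ has Lévy–Khintchine form with no positive jumps. Thus $K=\kappa_1+\kappa_2-k$ with $k\ge0$.

The identity $\psi-q=KH$ extends to $\mathbb D$ by analyticity and continuity. By (A1), $\psi(s,0)>q$ for large $s$. So $\kappa_1$ takes a positive value, and $\kappa_1(\infty)=\infty$ by convexity. The same holds for $\kappa_2$. ∎

Under (A2), the Cholesky decomposition gives $\Sigma=v_1v_1^{\mathsf T}+v_2v_2^{\mathsf T}$ with $v_1,v_2\in\mathbb R_+^2$. Put $g(u)=e^{-u}-1+u$. Form $\psi_n$ by restricting $\nu$ to $|x|>1/n$ and replacing the Gaussian term by

$$
\sum_{j=1}^2n^2g(s\cdot v_j/n)+\sum_{i=1}^2n^3g(s_i/n^2).
$$

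Then $\psi_n\to\psi$. Each $\psi_n$ is of compound Poisson type, with drifts at least $b_i+n$, which are positive for large $n$. Take $q_n=q$ if $q>0$, and $q_n=1/n$ otherwise. Lemma 7 gives (2).

### Normalization

At $s=0$, (2) reads $q=kH(0)$. This settles the case $q>0$.

Let $q=0$. If $\mu_1\ge0$, then $\psi(s,0)>0$ for all $s>0$, so $\kappa_1(s)>k$ for all $s>0$. The same holds for the second coordinate. Thus

$$
\mu_i\ge0\quad\Longrightarrow\quad k=0\ \text{ and }\ \kappa_i>0\text{ on }(0,\infty). \tag{13}
$$

If, say, $\mu_1>0$, divide $\psi(s,0)=\kappa_1(s)H(s,0)$ by $s$ and let $s\downarrow0$. This gives $\mu_1=\kappa_1'(0+)H(0)$, so $H(0)>0$. In the same way, $\mu_2=\kappa_2'(0+)H(0)$.

### Necessity of (A2)

Suppose that $\Sigma_{12}<0$ and that (2) holds. Then $\Sigma_{11},\Sigma_{22}>0$, and

$$n^{-2}(\psi(ns)-q)\to Q(s)=\tfrac12s\cdot\Sigma s.$$

Neither Lemma 7 nor (13) uses (A2). They give $Q=(\kappa_1+\kappa_2)H$ for new factors with $\kappa_i>0$.

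The equation $Q(1,z)=0$ has a root with $\Re z=-\Sigma_{12}/\Sigma_{22}>0$. By (F1), $H(1,z)\neq0$. Hence $\kappa_2(z)=-\kappa_1(1)<0$. But $z$ and $\kappa_2(z)/z$ both have positive real part, by (F1) and (F2), so their product is not a negative real number. This is a contradiction.

All of Theorem 1 except uniqueness is now proved.

## 5. The series, and uniqueness

Apply Kendall's identity to $X_2$ under each Esscher measure with density $e^{sX_1(t)-t\psi(s,0)}$, $s\ge0$. By uniqueness of Laplace transforms in $s$,

$$
t\,\mathbb P\big(T_2(x)\in dt,\ X_1(T_2(x))\in dy\big)\,dx=x\,\mathbb P\big(X_2(t)\in dx,\ X_1(t)\in dy\big)\,dt. \tag{14}
$$

This gives (3).

### Proof of Theorem 2

Fix any factorization (2). By (13), $k=0$ and $\kappa_i'(0+)\ge0$.

**Step 1: $X$ and $X^*$ have the same kernels $P_i$.** For $s\in i\mathbb R$ we have $\Re\kappa_1(s)\le0$, so we may put $\Lambda(s)=\Phi_2(-\kappa_1(s))$. Then $\Re\Lambda(s)\ge0$ and $\kappa_1(s)+\kappa_2(\Lambda(s))=0$. By (2), $\psi(s,\Lambda(s))=0$.

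Hence $e^{sX_1(t)+\Lambda(s)X_2(t)}$ is a martingale. It is bounded up to the finite time $T_2(x)$, at which $X_2=x$. Optional stopping gives

$$
\mathbb Ee^{sX_1(T_2(x))}=e^{-x\Lambda(s)}. \tag{15}
$$

The same argument applies to $X^*$, with the same $\Lambda$. The case of $P_2$ is symmetric.

Let $T_i^*$ be the passage times of $X_i^*$, and define kernels on $(0,\infty)$ by

$$
\mathcal T_i(x,dt)=\mathbb P(T_i^*(x)\in dt),\qquad \mathcal D_i(t,dy)=\mathbb P(-X_i^*(t)\in dy).
$$

Since the coordinates of $X^*$ are independent,

$$P_1=\mathcal T_2\mathcal D_1,\qquad P_2=\mathcal T_1\mathcal D_2.$$

**Step 2: a linear equation.** Put $\tilde m_i=\ell\mathcal D_i$. Take the ratio of (10) at $s'$ and at $s$, and let $w\downarrow0$. By monotone convergence, (5) holds with $\tilde m_i$ in place of $m_i$. By Frullani's integral, this is equivalent to

$$
\log\frac{\kappa_i(s)}{\kappa_i(s')}=\int\big(e^{-s'y}-e^{-sy}\big)\,(\ell+\tilde m_i)(dy).
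$$

Put $s=\Phi_i(w)$ and $s'=\Phi_i(w')$. Then

$$
\log\frac w{w'}=\int\big(e^{-w't}-e^{-wt}\big)\,\big[(\ell+\tilde m_i)\mathcal T_i\big](dt).
$$

Differentiating in $w$ and inverting the Laplace transform gives

$$
(\ell+\tilde m_i)\mathcal T_i=\ell . \tag{16}
$$

Applying $\mathcal D_{3-i}$ to both sides, we obtain

$$
\tilde m_1=(\ell+\tilde m_2)P_1,\qquad \tilde m_2=(\ell+\tilde m_1)P_2 . \tag{17}
$$

**Step 3: contraction.** Since $\kappa_i(s)/s$ is concave and nonnegative, $\kappa_i(2s)\le4\kappa_i(s)$. Given $t>0$, choose $s$ with $t\kappa_i(s)=\log2$, and put $W=e^{sX_i^*(t)}$. Then $\mathbb EW=2$ and $\mathbb EW^2\le16$. By Cauchy–Schwarz,

$$
1\le\mathbb E[W;W>1]\le4\,\mathbb P(X_i^*(t)>0)^{1/2}.
$$

Kendall's identity gives $\ell\mathcal T_i(dt)=\mathbb P(X_i^*(t)>0)\,\ell(dt)$, so $\ell\mathcal T_i\ge\ell/16$. By (16),

$$
\ell\mathcal D_i\mathcal T_i=\ell-\ell\mathcal T_i\le\tfrac{15}{16}\,\ell .
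$$

Iterating (17) writes $\tilde m_i$ as the first $n$ terms of (4) plus a remainder. The remainder is $\ell$, followed by $n$ blocks of the form $\mathcal D_j\mathcal T_j$, followed by $\mathcal D_i$. It is therefore at most $(15/16)^n\tilde m_i$. Since $\tilde m_i$ is locally finite on $(0,\infty)$, it follows that $\tilde m_i=m_i$.

Finally, concavity of $\kappa_i(s)/s$ bounds the left side of (5) by $\log(s/s')$. This gives the error bound. ∎

### Uniqueness in Theorem 1

First let $q=0$ and $\mu\ge0$. By (5), any other factorization has exponents $c_1\kappa_1$ and $c_2\kappa_2$ for constants $c_i>0$. By (15), $\Lambda$ depends only on $X$. So $\kappa_1+\kappa_2\circ\Lambda$ and $c_1\kappa_1+c_2\,\kappa_2\circ\Lambda$ both vanish on $i\mathbb R$. Hence $c_1=c_2$, and $H$ is then determined by (2).

In general,

$$
\psi(s)-\psi(s_1,0)-\psi(0,s_2)=\Sigma_{12}s_1s_2+\int(1-e^{-s_1x_1})(1-e^{-s_2x_2})\,\nu(dx)\ge0 .
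$$

With (A1), this shows that $\{s\in\mathbb R_+^2:\psi(s)\le q\}$ is compact. Let $\theta$ maximize $s_1+s_2$ on this set. Then $\psi(\theta)=q$, and both right partial derivatives of $\psi$ at $\theta$ are nonnegative. So the Esscher transform $\psi(\theta+\cdot)-q$ has nonnegative means and satisfies (A1) and (A2).

If $\theta=0$, we are in the first case. Otherwise $H(\theta)>0$, since $H$ does not vanish identically on either axis. Hence $k=\kappa_1(\theta_1)+\kappa_2(\theta_2)$. It follows that

$$\kappa_i(\theta_i+\cdot)-\kappa_i(\theta_i)\quad\text{and}\quad H(\theta+\cdot)$$

factorize the Esscher transform. These functions are unique up to the common constant, and Theorem 2 computes them. They determine $\kappa_i$, $k$ and $H$ by analytic continuation and the condition $\kappa_i(0)=0$. ∎

## 6. Proof of Theorem 3

Fix $T$. Almost surely $X$ is continuous at $T$. The reversed process

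$$\tilde X(u)=X(T)-X((T-u)-),\qquad X(0-)=0,$$

has the law of $X$ on $[0,T]$. Let $\tilde Z=-\tilde X+RL$ be its reflection. For $x\in\mathbb R^2$, put $c=R^{-1}(x+X(T))$. Then $R^{-1}\tilde Z(T)\le R^{-1}x$ if and only if $L(T)\le c$. We show that this is equivalent to survival.

Suppose that $L(T)\le c$. Put $V(t)=c-L((T-t)-)$, with $L(0-)=0$. This function is nonnegative, nondecreasing and càdlàg. From $RL\ge\tilde X$ we get

$$
RV(t)\le x+X(T)-\big(X(T)-X(t)\big)=x+X(t).
$$

So the pair survives.

Conversely, suppose that $V$ ensures survival. Since $R^{-1}$ has nonnegative entries, $V(T)\le c$. Put $L'(u)=c-V((T-u)-)$, with $V(0-)=V(0)$. Then $L'$ is nonnegative, nondecreasing and càdlàg, and $RL'\ge\tilde X$. By (F4), $L(T)\le L'(T)\le c$. This proves (6).

Thus the set of $x$ that survive to time $T$ is $\{x:R^{-1}x\ge W_T\}$, where $W_T=R^{-1}\tilde Z(T)$. These sets decrease in $T$, so $W_T\le W_{T'}$ almost surely for $T\le T'$.

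Under the net profit condition, $v=R^{-1}(\mu-(\varepsilon,\varepsilon))$ is nonnegative for small $\varepsilon>0$. Both coordinates of $X(t)-Rvt$ drift to $+\infty$. So $V(t)=vt$ ensures survival forever from some finite random $x$. Hence $W_\infty=\lim_nW_n$ is finite. Consequently $Z(T)$ converges in law to $RW_\infty$, and $\phi(x)=\mathbb P(W_\infty\le R^{-1}x)$. ∎

## 7. Proof of Theorem 4

### Part (i)

Start with the compound Poisson setting of Section 4, with the factors as constructed there. Run $Y=-X$ until it is killed at time $e_q$.

The path drifts until its first jump, at time $\sigma$. This jump starts an *excursion*, which lasts until $Y(t)-Y(\sigma-)$ first lies outside $(0,\infty)^2$. The path then drifts until the next jump, and so on. By the strong Markov property, per unit of drifting time:

* completed excursions with displacement in $dy$ occur at rate $\pi(dy)$;
* killing, whether during drift or inside an excursion, occurs at rate $q+\lambda-\hat\pi(0)=k$.

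Replace each completed excursion by a single jump with the same displacement. The result is $-X^*$, run up to an independent exponential time of rate $k$.

Let $\xi$ be the displacement of the unfinished excursion at the killing time, or $0$ if there is none. It is independent of the collapsed path, and

$$
\mathbb Ee^{-s\cdot\xi}=\frac{q+qG(s)}{k}=\frac{H(0)}{H(s)} .
$$

During an excursion, $Y(t)\ge Y(\sigma-)$, so the regulator $L$ does not move, whatever $R$ is. Collapsing excursions therefore commutes with reflection, and

$$Z(e_q)=Z^*(e_k)+\xi\quad\text{pathwise}.$$

Normalizing $H(0)=1$ is a linear time change of $X^*$, which turns $k$ into $q$. This proves (i) in the compound Poisson case.

In general, take the approximations of Section 4, with $H_n(1,1)=1$, along the subsequence of Lemma 7. Inequality (12) gives $\limsup k_n\le k$. Monotonicity gives $\limsup H_n(0)\le H(0)$. Since

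$$k_nH_n(0)=q=kH(0)>0,$$

both sequences converge, to $k$ and $H(0)$ respectively.

We may therefore renormalize so that $H_n(0)=H(0)=1$. The Laplace transforms of $X_n(1)$, $X_n^*(1)$ and $\xi_n$ then converge on $(0,\infty)^2$ to those of $X(1)$, $X^*(1)$ and $\xi$. So these variables converge in law, and the Lévy processes converge in the $J_1$ topology. By (F4), the identity passes to the limit.

### Part (ii)

**The functional equation.** By (F4), $L$ is continuous and $L(t)\le R^{-1}\sup_{u\le t}X(u)$. Hence $\mathbb EL(t)=O(t)$ as $t\to\infty$. The Kella–Whitt martingale [16] gives, for $s\in(0,\infty)^2$,

$$
\begin{aligned}
\mathbb Ee^{-s\cdot Z(t)}-1=\psi(s)\int_0^t\mathbb Ee^{-s\cdot Z(u)}du
&-(s_2-a_1s_1)\,\mathbb E\!\int_0^te^{-s_1Z_1}dL_2\\
&-(s_1-a_2s_2)\,\mathbb E\!\int_0^te^{-s_2Z_2}dL_1 .
\end{aligned}
$$

The measures $t^{-1}\mathbb E\int_0^t1\{Z_i\in\cdot\}\,dL_{3-i}$ have bounded mass. Divide by $t$, and let $t\to\infty$ along a sequence on which they converge vaguely. By Theorem 3 we obtain (8), where for now $f_1,f_2$ are the Laplace transforms of two unknown finite measures on $[0,\infty)$.

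The equation extends to $\mathbb D$. Set one variable to $0$, divide by the other, and let it decrease to $0$. This gives

$$\mu_1=f_2(0)-a_1f_1(0),\qquad \mu_2=f_1(0)-a_2f_2(0).$$

Hence $f_1(0)=\gamma$.

**Its solution.** By (2),

$$\psi(\Phi_1(w),\Phi_2(-w))=0,\qquad w\in i\mathbb R.$$

Substitute this point into (8) and multiply by $w/(\Phi_1(w)\Phi_2(-w))$. For $w\ne0$, and then at $w=0$ by continuity,

$$
A(w)f_1(\Phi_1(w))=B(w)f_2(\Phi_2(-w)).
$$

By Morera's theorem, the following function is entire:

$$
E(w)=\begin{cases}A(0)\,f_1(\Phi_1(w))\,A_+(w)/B_+(w),&\Re w\ge0,\\[2pt] B(0)\,f_2(\Phi_2(-w))\,B_-(-w)/A_-(-w),&\Re w\le0.\end{cases}
$$

By (F1) and (F3), all four Wiener–Hopf factors have modulus at least $1$ on the right half-plane. On the imaginary axis, $A$ and $B$ are $o(|w|)$ by (F2), so each factor is $o(|w|)$ there. By (F1), each factor has zero drift and is $o(|w|)$ on the whole half-plane.

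The $f_i$ are bounded, so $E(w)=o(|w|)$, and $E$ is constant. Since $\Phi_1(0)=0$, the constant is $A(0)\gamma$. Taking $w=\kappa_1(s_1)$ and $w=-\kappa_2(s_2)$ gives (7).

**The decomposition.** The process $X^*$ has the same means and the same $\kappa_i$ as $X$. It therefore has the same $f_1$ and $f_2$. If $f^*$ is the transform of $Z^*(\infty)$, then (8) gives $\psi f=(\kappa_1+\kappa_2)f^*$. That is, $f=f^*/H$. ∎

## 8. Proof of Theorem 5

Let $r_1,r_2$ be finite. For $z\ge0$, the set $\{x\ge0:R^{-1}x\ge R^{-1}z\}$ is the disjoint union of the quadrant $\{x\ge z\}$, the strip

$$
\{0\le x_2<z_2,\ \ x_1\ge z_1+r_2(z_2-x_2)\},
$$

and the analogous strip with the indices exchanged. The integrals of $e^{-s\cdot x}$ over the quadrant and the displayed strip are

$$
\frac{e^{-s\cdot z}}{s_1s_2}\qquad\text{and}\qquad\frac{e^{-s_1(z_1+r_2z_2)}-e^{-s\cdot z}}{s_1(s_2-r_2s_1)} .
$$

Let $F_1$ and $F_2$ be the Laplace transforms of $\phi(\cdot,0)$ and $\phi(0,\cdot)$. By Theorem 3, $\phi(u,0)=\mathbb P(Z_1(\infty)+r_2Z_2(\infty)\le u)$, and symmetrically. So (8) gives

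$$
F_1(s)=\frac{f(s,r_2s)}s=\frac{(r_2-a_1)f_1(s)}{\psi(s,r_2s)},\qquad
F_2(s)=\frac{f(r_1s,s)}s=\frac{(r_1-a_2)f_2(s)}{\psi(r_1s,s)} . \tag{18}
$$

Add the three integrals, put $z=Z(\infty)$, and take expectations:

$$
F(s)=\frac{(r_1r_2-1)f(s)}{(s_2-r_2s_1)(s_1-r_1s_2)}+\frac{F_1(s_1)}{s_2-r_2s_1}+\frac{F_2(s_2)}{s_1-r_1s_2}.
$$

Inserting (8) and (18) gives (9).

If $r_2=\infty$, the displayed strip is empty, and the same computation gives the stated form. The case $r_1=\infty$ is symmetric.

If both costs are infinite, then $\mu_1,\mu_2>0$, $A_+=\beta_1/\mu_1$, $B_-=\beta_2/\mu_2$ and $A_-=B_+=1$. So $f_i(s)=\mu_1\mu_2\,s/\kappa_i(s)$. Letting $s'\downarrow0$ in (5) gives the expression for $\kappa_i$ in (1). ∎

**Remark.** Eliminating $f_1$ and $f_2$ by (18) gives

$$
\psi(s)F(s)=\frac{\psi(s)-\psi(s_1,r_2s_1)}{s_2-r_2s_1}F_1(s_1)+\frac{\psi(s)-\psi(r_1s_2,s_2)}{s_1-r_1s_2}F_2(s_2).
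$$

This derivation uses only Theorem 3 and the functional equation of Section 7, and so does not need (A2). Under the net profit condition, it proves the kernel equation conjectured in [14] for every bivariate Lévy process with no positive jumps.

## 9. Proof of Theorem 6

Take $R=I$, so that the probability in question is $\phi_T(x)$. Here $\mu=0$ and $\mathbb P(X_i(1)>0)=1/\alpha$.

**The factors for $q=0$.** By scaling, $\ell P_1=\rho\,\ell$, where $\rho=\mathbb P(X_1(T_2(1))<0)$. Divide (14) by $xt$ and integrate over $x>0$ and $y<0$. Since $T_2(x)$ scales as $x^\alpha$, the left side becomes $\rho\,dt/(\alpha t)$. The right side becomes $(1/\alpha-\varrho)\,dt/t$. Hence $\rho=1-\alpha\varrho$, and likewise $\ell P_2=\rho\,\ell$.

Theorem 2 now shows that the exponents for $q=0$ are $c_is^p$, where

$$
p=\sum_{n\ge0}\rho^n=\frac1{\alpha\varrho}.
$$

The corresponding Bernstein factor $H^0$ is homogeneous of degree $\alpha-p$. It is nondecreasing, so $1\le p\le\alpha<2$. Normalize it by $H^0(1,1)=1$.

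**The factors for $q=1$.** From now on, let $\kappa_i$ and $H$ be the factors for $q=1$, and put $h(\lambda)=H(\lambda,\lambda)$. By scaling,

$$
\psi(s)-\lambda^{-\alpha}=\Big[\lambda^{-\alpha}h(\lambda)\big(\kappa_1(\lambda s_1)+\kappa_2(\lambda s_2)-1\big)\Big]\cdot\frac{H(\lambda s)}{h(\lambda)} .
$$

By Lemma 7 and uniqueness, as $\lambda\to\infty$ the two factors converge to $c_1s_1^p+c_2s_2^p$ and to $H^0(s)$. So $h$ is regularly varying with index $\alpha-p$, and $\kappa_i(2\lambda)-\kappa_i(\lambda)=\lambda^{p+o(1)}$. Summing dyadically, we get

$$
h(\lambda)=\lambda^{\alpha-p+o(1)},\qquad\kappa_i(\lambda)=\lambda^{p+o(1)},\qquad\beta_i(\lambda)=\lambda^{1-1/p+o(1)} .
$$

**Small values of $Z(e_1)$.** Put $u_i(t)=\mathbb E\exp\big(\lambda\inf_{v\le t}X_i^*(v)\big)$, which is nonincreasing in $t$. By time reversal and Theorem 4(i),

$$
\mathbb Ee^{-\lambda(Z_1+Z_2)(e_1)}=\frac{I(\lambda)}{h(\lambda)},\qquad I(\lambda)=\int_0^\infty e^{-t}u_1(t)u_2(t)\,dt .
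$$

Chebyshev's inequality for monotone functions and (10) give

$$
I(\lambda)\ge\mathbb Eu_1(e_1)\,\mathbb Eu_2(e_1)=\lambda^{-2(p-1)+o(1)} .
$$

For the upper bound, let $\lambda$ be large. Convexity gives $(\kappa_i(\lambda)-w)/(\lambda-\Phi_i(w))\ge\kappa_i(\lambda)/\lambda$. So by (10),

$$
u_i(t)\le2\,\mathbb Eu_i(e_{1/t})\le2\beta_i(1/t)\,\frac{\lambda}{\kappa_i(\lambda)} .
$$

Since $p<2$, the integral $\int_0^\infty e^{-t}\beta_1(1/t)\beta_2(1/t)\,dt$ is finite. Hence $I(\lambda)=\lambda^{-2(p-1)+o(1)}$. As $\alpha\chi=\alpha+p-2$,

$$
\mathbb Ee^{-\lambda(Z_1+Z_2)(e_1)}=\lambda^{-\alpha\chi+o(1)} .
$$

For any random variable $W\ge0$,

$$\mathbb P(W\le\varepsilon)\le e\,\mathbb Ee^{-W/\varepsilon},\qquad \mathbb Ee^{-\lambda W}\le\mathbb P(W\le\varepsilon)+e^{-\lambda\varepsilon}.$$

Apply these to $W=(Z_1+Z_2)(e_1)$, with $\lambda=\varepsilon^{-1-\delta}$ and $\delta>0$ arbitrarily small. This gives $\mathbb P(Z(e_1)\le\varepsilon x)=\varepsilon^{\alpha\chi+o(1)}$ as $\varepsilon\downarrow0$.

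**Removing the exponential time.** By (6) and scaling,

$$
\bar\phi_T:=\int_0^\infty e^{-u}\phi_{Tu}(x)\,du=T^{-\chi+o(1)} .
$$

Monotonicity gives $\phi_T(x)\le2\bar\phi_T$, which is the upper bound. For the lower bound, let $\delta>0$. Then

$$
\bar\phi_{T^{1+\delta}}\le T^{-1-\delta}\int_0^T\phi_v(x)\,dv+\phi_T(x).
$$

Since $p<2$, we have $\chi<1$. So the first term on the right is at most $T^{-\chi-\delta+o(1)}$, which is negligible compared with the left side. Hence $\phi_T(x)\ge T^{-\chi(1+\delta)+o(1)}$. Let $\delta\downarrow0$. ∎

## 10. What remains open

For negative Gaussian covariance, the duality and the kernel equation hold, but the factorization fails, and we have no formula for $F$ when jumps are also present. For finite horizons, Theorems 3 and 4(i) reduce the problem to independent coordinates, but we do not give a formula for general costs. The method does not solve the problem for three or more companies, because collapsing excursions removes only the jumps that affect all coordinates at once.

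## References

1. S. Asmussen and H. Albrecher, *Ruin Probabilities*, 2nd ed., World Scientific, 2010.
2. F. Avram, Z. Palmowski and M. Pistorius, A two-dimensional ruin problem on the positive quadrant, *Insurance Math. Econom.* 42 (2008).
3. E. S. Badila, O. J. Boxma, J. A. C. Resing and E. M. M. Winands, Queues and risk models with simultaneous arrivals, *Adv. Appl. Probab.* 46 (2014); arXiv:1211.2193.
4. G. Baker and A. Chatterjee, Minimal solutions to the Skorokhod reflection problem driven by jump processes and an application to reinsurance, arXiv:2512.24491.
5. J. Bertoin, *Lévy Processes*, Cambridge University Press, 1996.
6. S. Bochner, *Harmonic Analysis and the Theory of Probability*, University of California Press, 1955.
7. O. Boxma and J. Ivanovs, Two coupled Lévy queues with independent input, *Stochastic Systems* 3 (2013); arXiv:1306.2229.
8. J. W. Cohen, *Analysis of Random Walks*, IOS Press, 1992.
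9. J. W. Cohen and O. J. Boxma, *Boundary Value Problems in Queueing System Analysis*, North-Holland, 1983.
10. B. Duplantier, J. Miller and S. Sheffield, Liouville quantum gravity as a mating of trees, *Astérisque* 427 (2021).
11. P. Ernst, S. Franceschi and D. Huang, Escape and absorption probabilities for obliquely reflected Brownian motion in a quadrant, *Stochastic Process. Appl.* 142 (2021).
12. S. Franceschi and K. Raschel, Integral expression for the stationary distribution of reflected Brownian motion in a wedge, *Bernoulli* 25 (2019).
13. P. Greenwood and M. Shaked, Dual pairs of stopping times for random walk, *Ann. Probab.* 6 (1978).
14. J. Ivanovs and O. Boxma, A bivariate risk model with mutual deficit coverage, *Insurance Math. Econom.* 64 (2015); arXiv:1501.02927.
15. O. Kella and O. Boxma, Synchronized Lévy queues, arXiv:1911.03672.
16. O. Kella and W. Whitt, Useful martingales for stochastic storage processes with Lévy input, *J. Appl. Probab.* 29 (1992).
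17. A. E. Kyprianou, *Fluctuations of Lévy Processes with Applications*, 2nd ed., Springer, 2014.
18. S. Ramasubramanian, Duality for multidimensional ruin problem, arXiv:1412.2657. (A time-reversal duality related to Theorem 3, for a different notion of ruin.)
19. W. Whitt, *Stochastic-Process Limits*, Springer, 2002.
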